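\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\exc}{exc}
\def\PP{\mathbb P}\def\RR{\mathbb R}\def\EE{\mathbb E}\def\ZZ{\mathbb Z}
\def\N{\mathcal N}\def\X{\mathcal X}\def\K{\mathcal K}
\def\eps{\varepsilon}\def\Th{\Theta}

\title{Large and infinite minimal cutsets in first passage percolation\\ in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:}
The edges of $\ZZ^d$, $d\ge3$, carry i.i.d.\ capacities, bounded away from $0$ and $\infty$. We prove that, whatever their law, the origin lies on a cutset which is minimal up to distance $R$ with probability at least $R^{-o(1)}$. We also prove that infinite minimal cutsets exist almost surely, unless the surface area measure of the Wulff crystal is carried by a set of Hausdorff dimension zero. Outside this degenerate case, the disordered Ising ferromagnet thus has non-constant ground states from dimension three on, at any strength of the disorder. The proof rests on a regularity theory for minimal cutsets which requires no curvature of the flow constant.

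\section{First definitions and main results}

Let $d\ge3$. Each nearest neighbour edge $e$ of $\ZZ^d$ has a capacity $t(e)$. The capacities are independent, with a common law $\Lambda$ whose support is a compact subset of $]0,\infty[$. After a change of unit, $1\le t(e)\le b$. Nothing else is required of $\Lambda$.

For $A\subset\ZZ^d$, the cutset $\partial A$ consists of the edges going from $A$ to its complement, and its capacity is $V(A)=\sum_{e\in\partial A}t(e)$. The difference $V(A')-V(A)$ makes sense as soon as $A\triangle A'$ is finite. We say that $A$ is \emph{minimal in} $U\subset\ZZ^d$ if this difference is non-negative whenever $A\triangle A'$ is a finite subset of $U$. The cutset which determines the maximal flow through a domain \cite{Kesten,CT} has this property inside the domain.

An \emph{infinite minimal cutset} is a non-empty cutset $\partial A$ with $A$ minimal in $\ZZ^d$. If we put the spin $+1$ on $A$ and $-1$ elsewhere, this is the same as a non-constant ground state of the Ising ferromagnet with couplings $t(e)$. Let
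$$\pi(R)=\PP\big[\,0\text{ is an endpoint of an edge of }\partial A\text{ for some $A$ minimal in }\{|v|\le R\}\,\big].$$
By compactness and ergodicity, infinite minimal cutsets exist almost surely if and only if $\pi(R)$ does not tend to $0$.

\begin{thm}\label{main1}
For every $d\ge3$ and every law $\Lambda$ as above,
$$\lim_{R\to\infty}\frac{\log\pi(R)}{\log R}=0 .$$
\end{thm}

Let $\nu$ be the flow constant (see section \ref{secnu}) and $W=\{f\in\RR^d\,|\,\forall v\ \ f\cdot v\le\nu(v)\}$ its Wulff crystal. The \emph{surface area measure} of $W$ is the image of the area measure of $\partial W$ under the exterior unit normal.

\begin{thm}\label{main2}
Let $d\ge3$. If the surface area measure of $W$ is not carried by a set of Hausdorff dimension zero, then almost surely there exists an infinite minimal cutset.
\end{thm}

\begin{rem}
The restriction $d\ge3$ is essential. In the plane an infinite minimal cutset yields a bigeodesic, and for non-atomic laws there is none, according to the recent preprint \cite{OpenAI}. In exponential last passage percolation, the analogue of $\pi(R)$ for directions away from the axes decays polynomially \cite{BBS,BHS}.
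\end{rem}

\begin{rem}
The existence of non-constant ground states is an old question, see \cite{Wehr} and \cite[Question 1.1]{BGP}. The closest earlier result is due to Bassan, Gilboa and Peled \cite{BGP}. They answer it positively when $d\ge4$ and $\Lambda$ is sufficiently concentrated, by showing that the Dobrushin interface is localized. For $d=3$ this interface is expected to be rough. We do not prove that any given interface is localized. We show that the interfaces of all slopes, taken together, fill the space.
\end{rem}

\begin{rem}
The hypothesis of Theorem \ref{main2} holds if $\nu$ has a H\"older continuous gradient on the sphere, with any exponent, because $\nabla\nu$ then maps zero-dimensional sets to zero-dimensional sets. It also holds if one principal curvature of $\partial W$ is non-zero on a set of positive area.
\end{rem}

\begin{rem}
We do not settle the existence question completely, and we do not verify the hypothesis of Theorem \ref{main2} for any particular law. When it fails, for instance when facets cover almost all of $\partial W$, we obtain only Theorem \ref{main1}.
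\end{rem}

\section{Streams and the flow constant}

\subsection{Geometric notations}

We put $n=d-1\ge2$ and write the vertices as $v=(x,z)$ with $x\in\ZZ^n$. A vertex is \emph{over} $G\subset\RR^n$ if $x\in G$, and an edge is over $G$ if both its endpoints are. A \emph{height function of slope} $p\in\RR^n$ is a map $h(x,z)=z-p\cdot x-s_0$. Once $h$ is fixed, the \emph{column} of $A$ at $x$ is
$$A_x=\{\lceil h(x,z)\rceil\,|\,(x,z)\in A\}\subset\ZZ ,$$
and $\osc(A,G)$ is the infimum of the $r$ such that $\{h\le s\}\subset A\subset\{h\le s+r\}$ over $G$ for some $s$.

The symbol $|\cdot|$ denotes a cardinality or a Lebesgue measure. The convex sets in which we count lattice points contain large balls, so the two are comparable. The polar of a symmetric convex body $\Th$ is $\Th^\circ$. By John's theorem, $\Th$ is comparable to an ellipsoid and to a parallelepiped, and $|\Th|\,|\Th^\circ|$ is of order one.

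All the slopes will stay in a fixed bounded set. The constants $c$, $C$, and those implied by $\lesssim$, may depend on this set, on $d$ and on $\Lambda$.

\subsection{Minimal sets}

The capacity is submodular: $V(A\cap A')+V(A\cup A')\le V(A)+V(A')$. If $U$ is a finite subset of $A$ and $V(A\setminus U)\ge V(A)$, then
\begin{equation}\label{cut}
|\partial U|\le(1+b)\,\big|\{\text{edges between $U$ and $A\setminus U$}\}\big| .
\end{equation}
Together with the isoperimetric inequality, this gives the classical \emph{density estimates}. If $v\in A$ and \eqref{cut} holds for the subsets of $A$ within distance $r$ of $v$, then $A$ has at least $cr^d$ points within distance $r$ of $v$. If a cube of side $r$ meets $A$ and its complement, and $A$ is minimal in the triple cube, then the triple cube contains at least $cr^n$ edges of $\partial A$.

Let $X$ be the minimum of $\sum_{e\in E}t(e)$ over a deterministic family of sets $E$ having at most $m$ edges. It is a concave $\sqrt m$-Lipschitz function of the capacities. Talagrand's inequality for such functions of independent bounded variables \cite{Talagrand} gives
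\begin{equation}\label{tal}
\PP\big[|X-\EE X|\ge u\big]\le C\exp(-cu^2/m).
\end{equation}

\subsection{Two formulas for $\nu$}\label{secnu}

For a unit vector $v$, $\nu(v)$ is the limit of the expected minimal capacity, per unit area, of a cutset anchored on the boundary of a large square orthogonal to $v$ (see \cite{RT}). We extend $\nu$ by homogeneity and set $N(p)=\nu(P)$, where $P=(-p,1)$.

A random field is \emph{stationary} if it is a function of the capacities which commutes with the translations. A \emph{stream} is a stationary antisymmetric function $\sigma$ on the oriented edges, with $|\sigma|\le t$, which satisfies the node law at each vertex. Its mean is $f(\sigma)=(\EE\,\sigma(0,e_i))_{i\le d}$. For $H>0$ let
$$N_H(p)=\inf_\varphi\ \EE\sum_{i=1}^dt(\langle0,e_i\rangle)\,\big|P_i+\varphi(e_i)-\varphi(0)\big| ,$$
where $\varphi$ runs over the stationary fields on $\ZZ^d$ with $|\varphi|\le H$. We have
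\begin{equation}\label{dual}
N(p)=\lim_{H\to\infty}N_H(p)=\max_\sigma f(\sigma)\cdot P .
\end{equation}
Indeed, the limit is the distance, in a weighted $L^1$ space, from $P$ to the gradients of bounded stationary fields. The Hahn--Banach theorem identifies it with the maximum. All the cutsets with a given anchoring carry the same flux of $\sigma$, so $N(p)\ge f(\sigma)\cdot P$. Conversely, let $u(v)=P\cdot v+\varphi(v)$ and let $s$ be uniform in $[0,1]$. By the coarea formula, the expected capacity per column of $\{u\le s\}$ is the expectation in the definition of $N_H$. This set can be anchored at the price of a boundary term, so $N\le N_H$.

The function $N$ is convex and Lipschitz, and $N(p)\ge|p|$. The \emph{depth} of a stream at $p$ is $N(p)-f(\sigma)\cdot P\ge0$. The \emph{excess} of a set $E$ of oriented edges is $\exc(E)=\sum_E(t-\sigma)$. By the node law, $V(A')-V(A)=\exc(\partial A')-\exc(\partial A)$ when $A\triangle A'$ is finite.

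\subsection{Sections and boxes}

For a slope $p$, and for $0<\xi\le1$ and $H>0$, we define
$$D_p(q)=N(p+q)+N(p-q)-2N(p),\qquad \Th_\xi=\Th_\xi(p)=\{D_p\le\xi\},\qquad B(\xi,H)=H\,\Th_\xi^\circ .$$
The \emph{section} $\Th_\xi$ is a symmetric convex body, lying between the balls of radii $c\xi$ and $C$. For $\lambda\ge1$ we have $\Th_\xi\subset\Th_{\lambda\xi}\subset\lambda\Th_\xi$.

\begin{lem}\label{two}
For $q\in\partial\Th_\xi$ there are streams $\sigma^\pm$ of depth at most $\xi$ with $(f(\sigma^+)-f(\sigma^-))\cdot(q,0)=\xi$.
\end{lem}

\begin{proof}
Take streams which are optimal in \eqref{dual} for the slopes $p\mp q$, and call $d^\pm$ their depths at $p$. For these streams the scalar product equals $m=\xi+d^++d^-$. Mix each of them, with weight $\xi/m$, with one and the same stream of depth zero.
\end{proof}

\section{Sketch of the proof}

We pick a point of $\partial W$ at random and consider a large minimal cutset having the corresponding normal. We then apply the second moment method to the number of such cutsets through a given vertex, in the spirit of C\'ordoba's argument for the Kakeya problem \cite{Cordoba}. Two cutsets meeting at an angle $\theta$ contribute $w$ to the second moment if they fluctuate by at most $w$ over the distance $w/\theta$. If $a$ is the probability of an angle less than $\theta$, we therefore need $w\lesssim1/a$. We shall obtain $w\le\theta^{-\eps}a^{-1+1/(4n)}$.

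Since nothing is known about the curvature of $\nu$, we work in the boxes $B(\xi,H)$, whose shape varies with $\xi$. Section \ref{secgeo} controls them for almost every slope. In section \ref{secpaths} we decompose the difference of two almost optimal streams into paths. A minimal cutset can cross only few of these paths, and this forces it to be flat in the mean, with no loss from boundary terms. Section \ref{secflat} turns flatness in the mean into uniform flatness by an iteration in the manner of De Giorgi. Uniform flatness in turn improves the convergence of $N_H$ to $N$, which allows us to pass to a smaller $\xi$. In section \ref{secone} we deduce that one large cutset is flat at all scales around most of its points.

The induction on scales is inspired by quantitative homogenization \cite{AS}. Formula \eqref{dual} and the averaging of translates in section \ref{secwid} have periodic counterparts in \cite{CL,ChT}. Our condition \eqref{noise} is the usual balance between stiffness and disorder, made rigorous for harmonic surfaces in \cite{DEHP}.

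\section{Choice of the slopes}\label{secgeo}

Let $N^*$ be the Legendre transform of $N$. Its domain is the projection of $W=-W$ on $\RR^n$. Fix a compact set $\X$ of positive measure in the interior of this domain. For $x\in\X$, let $p(x)$ minimize $N(p)-x\cdot p$. These slopes are bounded, and $p(x)$ is unique for almost every $x$. Let $\mu$ be the image of the Lebesgue measure on $\X$ under $x\mapsto p(x)$. Let $Q_k(p)$ be the dyadic cube of side $2^{-k}$ containing $p$, and
$$a_k=\mu(Q_k(p))/k^2,\qquad\xi_k=2^{-k}a_k .$$

\begin{prop}\label{geo}
For $\mu$-almost every $p$ there exist $C_*$ and $k_*$ such that
\begin{equation}\label{R1}
\Th_\xi\subset C_*\log^2(2/\xi)\,(\xi/\xi')^{1/2}\,\Th_{\xi'}\qquad(0<\xi\le\xi'\le1),
\end{equation}
\begin{equation}\label{R2}
a_k\ge2^{-2nk},\qquad\Th_{\xi_k}\subset\{|q|\le2^{-k}\},\qquad\xi_k^n\,|\Th_{\xi_k}^\circ|\ge k^{-3}a_k^{\,n-1/4}\qquad(k\ge k_*).
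\end{equation}
\end{prop}

\begin{lem}\label{second}
Let $T$ be a symmetric convex body, $p_0\in\RR^n$, $0<\lambda\le1$ and $\beta,E>0$. Let $X\subset\X$ be measurable with $X-X\subset ET^\circ$. Suppose that for each $x\in X$ we have $p(x)\in p_0+T$, and $D_{p(x)}(q)\le\beta$ for some $q\in\partial(\lambda T)$. Then $|X|\lesssim\beta E^{n-1}\lambda^{-2}|T|^{-1}$.
\end{lem}

\begin{proof}
After a linear change of variables, $T$ lies between the balls of radii $1$ and $\sqrt n$. Let $g(x)$ be the maximum of $x\cdot p-N(p)$ over $p\in p_0+2T$. For $x\in X$, testing with $p(x)\pm q$ gives
$$g(x+y)+g(x-y)-2g(x)\ge2|y\cdot q|-\beta .$$
This is at least $\beta$ for one of the vectors $y=(\sqrt n\beta/\lambda)e_i$. The function $g$ is convex and its gradient varies by at most $C$. Thus the left side is non-negative, and its integral along any line parallel to $y$ is at most $C|y|^2$. The lines of this direction which meet $X$ have measure at most $CE^{n-1}$.
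\end{proof}

\begin{proof}[Proof of Proposition \ref{geo}]
We first show that
\begin{equation}\label{int}
\int\xi^n\,|\Th_\xi(p)|^{-2}\,dp\lesssim1 .
\end{equation}
This is close to the count of Macbeath regions in \cite{AAFM}; we use a logarithmic Laplace transform as in \cite{Klartag}. Let $F_p(x)=N(p)+N^*(x)-x\cdot p\ge0$ and $\K=\{F_p\le\xi\}$. If a stream has depth at most $\xi$, the opposite of the horizontal part of its mean is in $\K$. Lemma \ref{two} thus gives $\K-\K\supset\xi\Th_\xi^\circ$, whence $|\K|\gtrsim\xi^n/|\Th_\xi|$. The probability density proportional to $\exp(-F_p/\xi)$ is bounded by $3/|\K|$, so its covariance matrix $\Sigma$ satisfies $\det\Sigma\gtrsim|\K|^2$. As a function of $p$, its barycentre is bounded and is the gradient of a strictly convex function with Hessian $\Sigma/\xi$. Hence $\int\det(\Sigma/\xi)\,dp\lesssim1$, and \eqref{int} follows.

Let now $\xi=2^{-k}\le\xi'=2^{-j}$ and write $\Th(p)=\Th_{\xi'}(p)$. On $p+\Th(p)$, the function $N$ exceeds any of its supporting affine functions at $p$ by at most $\xi'$. Therefore, for $p'\in p+\Th(p)/2$, we have $\Th(p')\supset\Th(p)/4$, and the subgradients at $p'$ and $p$ differ by a vector of $2\xi'\Th(p)^\circ$.

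Suppose that $\lambda=k^2(\xi/\xi')^{1/2}<1$, and let $X$ be the set of the $x$ with $\Th_\xi(p(x))\not\subset\lambda\Th(p(x))$. If $x\in X$ and $p_0\in p(x)+\Th(p(x))/8$, the sections at $p_0$ and $p(x)$ agree within a factor $4$. For fixed $p_0$, the set of such $x$ satisfies Lemma \ref{second} with $T=\Th(p_0)/2$, $\beta=\xi$, $E=2\xi'$, and $\lambda/2$ in place of $\lambda$. By Fubini's theorem and \eqref{int},
$$|X|\lesssim\int\frac{\xi\,\xi'^{\,n-1}}{\lambda^2|\Th(p_0)|^2}\,dp_0\lesssim k^{-4}.$$
This is summable over $j\le k$, and the Borel--Cantelli lemma gives \eqref{R1}.

The cubes of side $2^{-k}$ with $a_k<2^{-2nk}$ have total mass at most $Ck^22^{-nk}$, which is summable. Next apply Lemma \ref{second} to the ball $T$ of radius $\sqrt n\,2^{-k}$, with $\lambda=1/\sqrt n$, $\beta=\xi_k$ and $E=C2^{-k}$. In a dyadic cube $Q$, the slopes which violate the second part of \eqref{R2} have mass at most $C\mu(Q)/k^2$. This is summable too.

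For the third part, let $p=p(x)$. There is $x'$ with $p(x')\in Q_k(p)$ and $\omega=|x'-x|\gtrsim\mu(Q_k(p))^{1/n}\gtrsim a_k^{1/2}$. The supporting functions at $p(x')$ and $p$ give $D_p(q)\ge|(x'-x)\cdot q|-C\omega2^{-k}$. So the section at $\xi'=\omega2^{-k}$ has width at most $C2^{-k}$ in the direction $x'-x$. By \eqref{R1}, the width of $\Th_{\xi_k}$ in this direction is at most $CC_*k^2a_k^{1/4}2^{-k}$ for $k$ large. As $\Th_{\xi_k}^\circ$ also contains the ball of radius $2^k$, the bound on its volume follows.
\end{proof}

\section{Paths crossing a cutset}\label{secpaths}

\subsection{Decomposition of a difference of streams}

The slope $p$ is fixed. A number $w$, larger than a suitable constant, is a \emph{width for} $\xi$ if $N_w(p+q)<N(p+q)+\xi$ for all $q\in\Th_\xi$. For each such $q$ we then have a field $u$, within distance $w$ of a height function of slope $p+q$, whose energy is less than $N(p+q)+\xi$.

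Let $\sigma$ have depth at most $\xi'$ at $p$, where $\xi'\ge\xi$. Its depths at $p+q$ and $p-q$ are non-negative and add up to at most $3\xi'$. Hence, for each oriented edge $(v,v')$,
\begin{equation}\label{sheet}
\EE\big[(t-\sigma(v,v'))\,(u(v')-u(v))_+\big]\le4\xi' .
\end{equation}

An \emph{increment} of a path is the difference of two of its points. Given random paths $\Gamma_1,\dots,\Gamma_r$ and disjoint sets $I,O\subset\ZZ^d$, we put
$$\N(I,O)=\sum_{i=1}^r\EE\,\big|\{v\in\ZZ^d\,|\,v+\Gamma_i\text{ meets both $I$ and $O$}\}\big| .$$

\begin{lem}\label{paths}
Let $w$ be a width for $\xi$, and let $\rho\ge w$. There exist a stream $\sigma$ of depth at most $\xi$ and a bounded number of random finite paths $\Gamma_i$ such that:

(a) their increments $(y,z)$ satisfy $y\in C_0\rho\Th_\xi^\circ$ and $|z-p\cdot y|\le C_0\rho$;

(b) the convex hull of the horizontal parts of their increments contains $\rho\Th_\xi^\circ$;

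(c) if $I,O$ are deterministic and $U$ is a random set with $I\subset U\subset O^c$, then
$$\EE\sum_{\partial U}(t-|\sigma|)\gtrsim(\xi/\rho)\,\N(I,O).$$
\end{lem}

\begin{proof}
For $q\in\partial\Th_\xi$, take $\sigma^\pm$ from Lemma \ref{two} and set $\sigma_q=(\sigma^++\sigma^-)/2$ and $J=(\sigma^+-\sigma^-)/2$. Then $|J|\le t-|\sigma_q|$. By the node law, the Markov chain which jumps proportionally to $J_+$ preserves the measure $m(v)=\sum_{v'}J_+(v,v')$. Start it from the measure $m/T$ and run it for $T$ steps. This gives a stationary measure on paths, which uses each edge with total weight $|J|$.

Cut each path into successive pieces, ending a piece as soon as $q\cdot x$ has increased by $2\rho$ along it, and drop the remainder. A path along which $q\cdot x$ increases by $\Delta$ gives at least $\Delta/(3\rho)-1$ pieces. By stationarity, the expected weight of the pieces which start at a given vertex is at least $\xi/(6\rho)-C/T$. This exceeds $\xi/(7\rho)$ for $T$ large.

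By \eqref{sheet}, for $q'\in\Th_\xi$, the total variation along a piece of the field $u$ of slope $p+q'$ is at most $C\rho$ on average. The oscillation of $z-(p+q')\cdot x$ is therefore at most $C\rho+2w$ on average. We use this for $q'=0$ and for $n$ vectors of $\Th_\xi$ whose symmetric convex hull contains $c\Th_\xi$. By Markov's inequality, the pieces satisfying (a) carry at least half of the weight if $C_0$ is large. Let $\Gamma_q$ have the normalized law of their shapes. A piece which meets $I$ and $O$ crosses $\partial U$, so (c) holds for $\sigma_q$ and $\Gamma_q$.

Finally, choose boundedly many $q_i\in\partial\Th_\xi$ such that the sets $q_i+\Th_\xi/C_0$ cover $\partial\Th_\xi$. Let $\sigma$ be the average of the $\sigma_{q_i}$, and $\Gamma_i=\Gamma_{q_i}$. For each $q\in\partial\Th_\xi$, one of these paths has a horizontal displacement $y$ with $q\cdot y\ge\rho$. This gives (b).
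\end{proof}

\begin{lem}\label{transl}
Let $h$ have its slope in $p+\Th_\xi$. Let $I\subset U\subset O^c$, $G\subset\RR^n$ and $G^+=G+C\rho\Th_\xi^\circ$. Let $Z$ be the set of the vertices over $G^+$ which are not in $I\cup O$, and $E$ the set of the edges of $\partial U$ over $G^+$. Then, for $y\in\rho\Th_\xi^\circ\cap\ZZ^n$,
$$\sum_{x\in G}|U_x\triangle U_{x+y}|\lesssim\N(I,O)+|Z|+\rho|E| .$$
\end{lem}

\begin{proof}
Fix realizations of the $\Gamma_i$ for which the cardinalities in the definition of $\N$ do not exceed their means. Let $(y,z)$ be an increment of one of them. If exactly one of $v$ and $v+(y,z)$ is in $U$, then either one of these two points is in $Z$, or the corresponding translate of the path meets $I$ and $O$. By (a), this translation shifts the heights by at most $C\rho$. Shifting a column by $j$ changes it in at most $|j|$ points per vertical edge of $\partial U$. The bound thus holds for the horizontal parts of the increments. It also holds for the unit vectors, for which the left side is $\lesssim|E|$.

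By the triangle inequality, it suffices to write a general $y$ as a sum of boundedly many such vectors. By (b) and Carath\'eodory's theorem, $y$ is a sum of $n+1$ vectors $\lambda y'$, where $0\le\lambda\le1$ and $y'$ is the horizontal displacement along a subpath. Stromquist and Woodall \cite{SW} proved that, given $m$ non-atomic finite measures on an interval, some union of at most $m$ intervals carries the proportion $\lambda$ of each of them. We apply this to the positive and negative variations of the horizontal coordinates along the subpath, viewed as a polygonal curve. It shows that $\lambda y'$ is a sum of at most $2n$ horizontal increments of this curve. Rounding their endpoints to vertices costs boundedly many unit vectors.
\end{proof}

\subsection{Comparison with a bowl}

Fix a height function $h$, a number $H$, and a convex set $\Omega\subset\RR^n$, possibly $\RR^n$ itself. A set $A$ is \emph{admissible over} $G$ if:
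\begin{itemize}
\item $\{h\le-H\}\subset A\subset\{h\le H\}$ over $G$, and $A=\{h\le0\}$ over $G\setminus\Omega$;
\item $A$ is minimal in the part of the slab $\{-H<h\le H\}$ which is over $G\cap\Omega$.
\end{itemize}
If $G$ is convex and contains a ball of radius $cH$, a comparison with $\{h\le0\}$ shows that $\partial A$ has at most $C|G|$ edges over $G$. We call this the \emph{area bound}. A level $s$ is \emph{allowed} if $s\ge0$, or if $\Omega=\RR^n$ and $s\ge-H$.

A \emph{corridor} over $G$ is a pair $(I,O)$ of disjoint sets of vertices over $G$, such that $I\supset\{h\le-H\}$ and $O\supset\{h>H\}$ over $G$. Its \emph{volume} is the number of the remaining vertices over $G$. The set $A$ \emph{fits} the corridor if $I\subset A\subset O^c$.

Let $\sigma$ and $\N$ be given by Lemma \ref{paths} for $(\xi,\rho)$. Let $\xi^\flat\le\xi$, let $w\le H$ be a width for $\xi^\flat$, let $h$ have its slope in $p+\Th_{\xi^\flat}/2$, and put $B=B(\xi^\flat,H)$. Choose $q_1,\dots,q_n\in\Th_{\xi^\flat}/2$ whose symmetric convex hull contains $c\Th_{\xi^\flat}$. The \emph{bowl}
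$$\psi(x)=\big(\max_i|q_i\cdot x|-H\big)_+$$
vanishes on $2B$ and exceeds $2H$ outside $(C_1/2)B$, where $C_1\ge4$ is an integer depending only on $d$. For an allowed level $s$, let $Z_j=\{h\le\psi+s+4jw\}$, and let $Y_j$ be the part of $Z_{j+1}\setminus Z_j$ over $C_1B$.

\begin{lem}\label{bowl}
There are numbers $\beta_j\ge0$, $j\ge1$, with $\sum\beta_j\lesssim|B|$ and the following property. Suppose that a corridor $(I,O)$ over $C_1B$ satisfies, for some $j\ge1$ and $u>0$,
$$\N(I\setminus Z_{j+1},\,O\cup Z_j)>C\rho\,\big(\beta_j+|Y_j\setminus O|/w+u\big).$$
Then the probability that a set admissible over $C_1B$ fits it is at most $C\exp(-c\xi^2u^2/|B|)$.
\end{lem}

\begin{proof}
Call \emph{competitor} a set obtained by adding to $Z_0$ finitely many vertices over $C_1B$. In its capacity we count only the edges having an endpoint over $C_1B$. Let $X_j$ be the least capacity of a competitor included in $Z_j$, attained at $A_j$. We have $X_j\le V(Z_0)\lesssim|B|$. Put $\beta_j=\EE(X_j-X_{j+1})/\xi$.

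The set $Z_j$ is a union of $2n+1$ half-spaces with slopes in $p+\Th_{\xi^\flat}$. Replace each of them by the sublevel set of the corresponding field in \eqref{sheet}, the level being raised by an independent uniform variable in $[w,2w]$. We obtain a random set $A'$ with $Z_j\subset A'\subset\{h\le\psi+s+4jw+3w\}$. By \eqref{sheet}, each edge contributes at most $C\xi/w$ to the expected excess of $\partial A'$.

Let $F$ be a competitor, $U=F\setminus A'$, and $E$ the set of the edges from $A'$ to $U$. By submodularity, $V(F)-V(F\cap A')\ge V(A'\cup U)-V(A')$. Expressing the right side with excesses, we get
\begin{equation}\label{comp}
V(F)\ge X_{j+1}+\sum_{\partial U}(t-|\sigma|)-2\exc(E).
\end{equation}
The edges of $E$ end in $Y_j\cap U$. With $j=0$ and $F=A_i$, this gives $\EE(X_1-X_i)\lesssim\xi|Y_0|/w\lesssim\xi|B|$ for all $i$. Thus $\sum\beta_j\lesssim|B|$.

Let $X$ be the least capacity of a competitor $F$ having at most $C|B|$ boundary edges and such that $I\setminus Z_{j+1}\subset F\subset Z_j\cup O^c$. For such an $F$, the set $U$ contains $I\setminus Z_{j+1}$ and avoids $O\cup Z_j$. By \eqref{comp}, Lemma \ref{paths}(c) and the hypothesis, $\EE X\ge\EE X_j+\xi u$.

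Suppose that an admissible set $A$ fits the corridor, and let $R$ be the part of $A\setminus A_j$ over $C_1B$. As $s$ is allowed, $R$ lies in the slab, over $\Omega\cap(C_1/2)B$. Submodularity and the minimality of $A$ give
$$V(A_j\cup R)-V(A_j)\le V(A)-V(A\setminus R)\le0 .$$
So $A_j\cup R$ competes for $X$, and $X\le X_j$. We conclude by applying \eqref{tal} to $X$ and $X_j$.
\end{proof}

\section{Flatness of the minimal sets in a box}\label{secflat}

\subsection{Statement}

Fix $0<\eps<1$ and a slope $p$ satisfying \eqref{R1}. From now on the constants may also depend on $\eps$ and $C_*$. Let $L$ be large, $\ell=\log L$ and $K=L^{\eps/(4n)}$. Let $\xi_0\in[L^{-3n},1]$ and $w_0\le L^{3n}$ satisfy
\begin{equation}\label{hyp}
(w_0\xi_0)^n\,|\Th_{\xi_0}^\circ|\ge L^\eps .
\end{equation}
Then $w_0\gtrsim L^{\eps/n}$. Since $\xi\Th_\xi^\circ$ increases with $\xi$, and $n\ge2$,
\begin{equation}\label{noise}
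\xi^2|B(\xi,H)|\ge L^\eps(H/w_0)^2=K^{3n}L^{\eps/4}(H/w_0)^2\qquad(\xi_0\le\xi\le1,\ H\ge w_0).
\end{equation}

A number is \emph{logarithmic} if it lies between $\ell^{-\kappa}$ and $\ell^\kappa$, with $\kappa$ independent of $L$. An event is \emph{overwhelming} if its probability is at least $1-\exp(-(LH)^c)$. An intersection of $(LH)^C$ overwhelming events is overwhelming. The \emph{defect} of $A$ over $G$ is the mean of $|A_x\triangle A_{x'}|/H$ over $x,x'\in G\cap\ZZ^n$. We put $C_2=C_1+1$.

\begin{prop}\label{flat}
Given a logarithmic number $\eta$, there exist logarithmic numbers $\delta$, $\gamma_0$ and a constant $\kappa$ such that the following holds for $L$ large, $\xi\in[\xi_0,1]$, $H\ge\ell^\kappa w_0$ and $B=B(\xi,H)$. The slope of $h$ is in $p+\Th_\xi$ in (i), and in $p+\Th_\xi/2$ in (iii)--(v).

(i) Let $G$ be a convex set of diameter at most $(LH)^{5n}$ which contains a translate of $B$. There is a deterministic family of at most $\exp(K^{3n}|G|/|B|)$ corridors over $G$, of volume at most $\eta H|G|$, such that, on an overwhelming event, every set admissible over $G$ fits one of them.

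(ii) The number $\ell^\kappa w_0$ is a width for $\xi$.

(iii) Let $s$ be allowed. On an overwhelming event, if $A$ is admissible over $C_1B$ and has at most $\delta H|B|$ points of height larger than $s$ over $C_1B$, then $A\subset\{h\le s+\eta H\}$ over the origin.

(iv) Let $\xi\le K^{-1/2}$ and $\Omega=\RR^n$. On an overwhelming event, if $A$ is admissible over $C_2B$ and its defect over $C_2B$ is at most $\delta$, then $\osc(A,B)\le\eta H$.

(v) Let $\xi\le K^{-1}$ and $\Omega=\RR^n$. On an overwhelming event, if $A$ is admissible over $C_1B$, then $\osc(A,x+\gamma_0B)\le\eta H$ for all but $\eta|B|$ points $x$ of $B\cap\ZZ^n$.
\end{prop}

The estimates are uniform in $h$, $\Omega$ and $s$. They remain true after a translation, or if up and down are exchanged together with $A$ and its complement.

We prove (i) directly for $\xi\ge K^{-2}$. For smaller $\xi$ we deduce it from (v) at $K\xi$. We then deduce (ii)--(v) at $\xi$ from (i) on $[\xi,1]$. Each round extends the range of $\xi$ by a factor $K$. The number of rounds does not depend on $L$, so all the parameters remain logarithmic.

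\subsection{Counting the corridors: proof of (i)}

Suppose first that $\xi\ge K^{-2}$, so that $|B|\lesssim(K^2H)^n$. Divide the slab into cubes of side $c\eta H$. Those near the boundary of the slab, of $G$ or of $G\cap\Omega$ have total volume $\lesssim\eta H|G|$. By the density estimate and the area bound, so do the other cubes which meet both $A$ and its complement. We label each cube as full, empty or undecided. There are at most $\ell^CK^{2n}|G|/|B|$ cubes, so the labellings with undecided volume $\lesssim\eta H|G|$ form the required family, once $\eta$ is divided by a constant.

Suppose now that $\xi<K^{-2}$, and let $B'=B(K\xi,H)$. By \eqref{R1}, $K^{-1}B\subset B'\subset K^{-1/3}B$ and $\Th_\xi\subset\Th_{K\xi}/2$. Cover $G$ by translates of $B'$ with bounded overlap. Those whose $C_1$-fold dilate meets $\partial G$ or $\partial(G\cap\Omega)$ cover a volume $\lesssim K^{-1/3}|G|$. Over each of the others, either $A=\{h\le0\}$ or (v) applies.

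Tile $\RR^n$ by translates of a parallelepiped $T$ with $T-T\subset\gamma_0B'$ and $|T|\gtrsim|\gamma_0B'|$. Outside tiles of total volume $\lesssim\eta|G|$, each tile can be labelled by a multiple $s$ of $\eta H$ such that $\{h\le s\}\subset A\subset\{h\le s+3\eta H\}$ over it. There are at most $\ell^CK^n|G|/|B|$ tiles and $C/\eta$ labels, and we conclude as before.

\subsection{Averaging a corridor: proof of (ii)}\label{secwid}

Let $p'\in p+\Th_\xi$, $P'=(-p',1)$ and $h(v)=P'\cdot v$. Let $G=\Omega$ be a cube of integer side $M$ close to $(LH)^{4n}$. Consider the sets lying between $\{h\le-H\}$ and $\{h\le H\}$ and equal to $\{h\le0\}$ over $G^c$. Let $X$ be their least capacity, counting the edges with an endpoint over $G$. The anchored level sets of section \ref{secnu} give $\EE X\le N_{H/2}(p')M^n+CHM^{n-1}$.

A minimizer is admissible. On an overwhelming event it therefore fits one of the corridors given by (i) for $\eta=1/\ell$. For each corridor, minimize the capacity among the above sets which fit it and have at most $CM^n$ boundary edges. Apply \eqref{tal} to $X$ and to all these minima. It follows that there is a \emph{deterministic} corridor whose minimizer $A(t)$ satisfies
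$$M^{-n}\,\EE V(A(t))\le N_{H/2}(p')+C(K^{3n}/|B|)^{1/2}+CH/M .$$
Put $\chi(y,t)=\mathbf 1_{y\notin A(t)}-\mathbf 1_{h(y)>0}$ and
$$\varphi(v)=M^{-n}\sum_{y\in\ZZ^d}\chi\big(v-y,\,t(\cdot+y)\big).$$
This field is stationary. Only the vertices outside $I\cup O$ give random terms, so $\varphi$ takes its values in a deterministic interval of length at most $H/\ell$.

The differences of $\mathbf 1_{h>0}$ along the edges of direction $e_i$ with an endpoint over $G$ add up to $M^nP'_i+O(M^{n-1})$. Thus $P_i'+\varphi(e_i)-\varphi(0)$ is, up to $O(1/M)$, $M^{-n}$ times a sum of differences of indicator functions of translated minimizers. By the triangle inequality and stationarity, the energy of $\varphi$ is at most $M^{-n}\EE V(A(t))+C/M$. After subtracting a constant from $\varphi$ and using \eqref{noise}, we obtain
$$N_{H/4}(p')\le N_{H/2}(p')+C\xi L^{-\eps/8}w_0/H .$$
We sum over the dyadic values of $H$ above the threshold of (i). By \eqref{dual}, this proves (ii).

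\subsection{An inequality of Caccioppoli type}

Let $\tau,\gamma,\eta'$ be logarithmic and at most $1/\ell$. Let $w$ be the width given by (ii), and let $H/w$ be larger than a suitable logarithmic number. We use Lemma \ref{bowl} with $\xi^\flat=\xi$ and $\rho=\gamma H$. For $A$ admissible over $C_1B$, put
$$m=\frac1\tau\Big(\eta'+\frac{|A\setminus Z_0|}{H|B|}\Big),$$
the points being counted over $C_1B$. We claim that, on an overwhelming event, every such $A$ admits a level $s'\in[s,s+\tau H]$ for which the part $U$ of $A\cap\{h>\psi+s'\}$ over $C_1B$ satisfies
\begin{equation}\label{cacc}
|\partial U|\lesssim m|B|,\qquad\sum_x|U_x\triangle U_{x+y}|\lesssim(\gamma m+\eta')H|B|\quad(y\in\gamma B\cap\ZZ^n).
\end{equation}

Indeed, by (i), $A$ fits one of $\exp(CK^{3n})$ corridors $(I,O)$ of volume $\lesssim\eta'H|B|$. The sets $Y_j\setminus O$ have at most $C\tau mH|B|$ points in all. So there is $j\ge1$ with $4(j+1)w\le\tau H$ and $\beta_j+|Y_j\setminus O|/w\lesssim m|B|$. Apply Lemma \ref{bowl} with $u=\eta'|B|$ to all the corridors. By \eqref{noise}, on an overwhelming event,
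$$\N(I\setminus Z_{j+1},O\cup Z_j)\lesssim\gamma Hm|B| .$$
Choose $s'$ between $s+4jw$ and $s+4(j+1)w$ so that at most $C|Y_j\setminus O|/w$ edges join $U$ to $A\setminus U$. Then \eqref{cut} gives the first half of \eqref{cacc}. The set $U$ is over $(C_1/2)B$, and Lemma \ref{transl} with $G=(3C_1/4)B$ gives the second half, since $|Z|\lesssim(\eta'H+w)|B|$.

\subsection{The iteration: proof of (iii)}

By \eqref{R1} there is a logarithmic $\lambda\ge\ell$ such that $C_1B(\lambda\xi,H)\subset B(\xi,H)$ whenever $\xi_0\le\xi\le1/\lambda$. We may assume that $\eta\le1$, and we choose successively
$$\tau=\eta/(2\ell),\qquad\gamma=\tau\lambda^{-n}/\ell,\qquad\delta=\tau\gamma^n/\ell,\qquad\eta'=\delta\lambda^{-n}/\ell .$$
Under the hypothesis of (iii), $m\lesssim\delta/\tau$. By \eqref{cacc}, $U$ has at most $C|\gamma B|/\ell$ non-empty columns. So for each $x$ we have $U_{x+y}=\varnothing$ for at least half of the $y\in\gamma B$. Averaging \eqref{cacc} over $y$, we find
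$$|U|\le C(\gamma\delta/\tau+\eta')H|B|\le\delta\lambda^{-n}H|B| .$$
Recall that $\psi=0$ on $B$ and that $|B(\lambda\xi,H)|\ge\lambda^{-n}|B|$. If $\lambda\xi\le1$, the hypothesis of (iii) thus holds for $(\lambda\xi,s+\tau H)$.

After at most $\ell$ steps we reach a value $\xi>1/\lambda$, for which $|B|\lesssim(\lambda H)^n$, and a level $s''\le s+\eta H/2$. The set $A$ then has at most $C\delta\lambda^nH^d\le C(\tau H)^d/\ell$ points above $s''$ over $C_1B$. By the density estimate, it has no point of height larger than $s+\eta H$ over the origin.

\subsection{Proofs of (iv) and (v)}

Let $G=C_2B$. By \eqref{R1}, $G$ contains a ball of radius $K^{1/5}H$. By Markov's inequality and the area bound, some column $A_{x_0}$ is a union of boundedly many intervals and satisfies $\sum_{x\in G}|A_x\triangle A_{x_0}|\lesssim\delta H|G|$. Let $s$ be the bottom of the lowest interval of length $\sqrt\delta H$ which is disjoint from $A_{x_0}$. Over $G$, the complement of $A$ has $\lesssim\sqrt\delta H|G|$ points below $s$.

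In this interval, $A$ has $\lesssim\delta H|G|$ points over $G$. For some level of the interval, the part $U$ of $A$ which is over $G$ and above this level is therefore joined to $A\setminus U$ by $\lesssim(\sqrt\delta+K^{-1/5})|G|$ edges. By \eqref{cut}, $U$ meets $\lesssim\sqrt\delta|G|$ columns. Hence $A$ has $\lesssim\sqrt\delta H|G|$ points above $s$ over $G$. For $\delta$ small, we apply (iii) with $\eta/3$, upwards and downwards, at all the points of $B\cap\ZZ^n$ and all the integer levels. This proves (iv).

For (v), use \eqref{cacc} with $s=-H$, so that $m\lesssim1/\tau$. Over $2B$ we have $|A_x\triangle A_{x'}|\le|U_x\triangle U_{x'}|+C\tau H$. By \eqref{R1} there is a logarithmic $\gamma_0$ such that $B'=B(\xi/\gamma_0,H)$ satisfies $2C_2B'\subset\gamma B$. The mean over $x\in B$ of the defect of $A$ over $x+C_2B'$ is then $\lesssim\tau+\gamma/\tau+\eta'$. We choose the parameters so that this is at most $\eta\delta/\ell$, with $\delta$ given by (iv). Since $B'\supset\gamma_0B$, Markov's inequality and (iv) give (v). This ends the proof of Proposition \ref{flat}.

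\section{A cutset which is flat at all scales}\label{secone}

Let $\Xi$ be a set of slopes on which Proposition \ref{geo} holds with the same $C_*$ and $k_*$. For $p\in\Xi$ put
$$w_k=w_k(p)=2^{\eps k}a_k^{-1+1/(4n)} .$$
This sequence increases. By \eqref{R2}, for $k$ large, \eqref{hyp} holds with $L=2^k$, $\xi_0=\xi_k$ and $w_0=2^{-\eps k/4}w_k$. Proposition \ref{flat} then applies to every $H\ge w_k$, and we say that we use it \emph{at rank} $k$. Let $J$ be a large integer, $J'=\lfloor J-\sqrt J\rfloor$, and let $r_p$ be the least power of $2$ which exceeds $2^{J'}w_J$. In this section $h(x,z)=z-p\cdot x$.

\begin{prop}\label{one}
There exist $k_0$ and $\kappa$ with the following property. For $J$ large and $p\in\Xi$, there is a random set $S$ of vertices over $[0,r_p[^n$, with at most one vertex in each column, such that $\EE|S|\ge r_p^n/2$ and:

(a) each $v\in S$ is an endpoint of an edge of $\partial A$, for a set $A$ which is minimal in the ball of radius $2^{J'}$ around $v$;

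(b) for $v=(x,z)$ and $v'=(x',z')$ in $S$, and for $k_0\le k\le J'$,
$$|h(v)|\lesssim w_J,\qquad|h(v)-h(v')|\lesssim w_k+k^\kappa2^{-k}|x-x'| .$$
\end{prop}

\subsection{Construction}

Let $\Omega=J^{-\kappa_1}B(\xi_J,w_J)$, and let $A$ minimize the capacity among the finite modifications of $\{h\le0\}$ over $\Omega$. Each component of the modification touches $\partial\{h\le0\}$ and has at most $C|\Omega|$ boundary edges. So $A$ is admissible for $H\ge C|\Omega|$.

If $A$ is admissible for some $H\ge w_J$, it differs from $\{h\le0\}$ in at most $CH|\Omega|$ points. For $\kappa_1$ large, Proposition \ref{flat}(iii) at rank $J$, with $s=0$, shows that $A$ is admissible for $H/2$. Thus, with probability tending to $1$,
\begin{equation}\label{conf}
\{h\le-w_J\}\subset A\subset\{h\le w_J\}.
\end{equation}
We work on this event. Let $H^\sharp=J^{\kappa_2}w_J$, $\xi^\flat=J^{\kappa_3}\xi_J$ and $G=B(\xi^\flat,H^\sharp)$. The exponent $\kappa_2$ is fixed below. Then \eqref{R1} allows us to choose $\kappa_3$ so that $C_1G\subset\Omega$. By \eqref{R2}, $G$ contains a ball of radius $J^{-C}2^Jw_J$, which is much larger than $r_p$.

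From now on $H$ runs over the powers of $C_2$ which exceed $w_{k_0}$. Let $k(H)$ be the largest $k\le J'$ with $w_k\le H$. If $k(H)=k$ and $H\le2C_2w_J$, then $H\le2^{Ck}$, so there are at most $Ck$ such values of $H$. Put $B_H=B(k^\kappa\xi_k,H)$ with $k=k(H)$. The exponent $\kappa$ is fixed below, and $k_0$ is so large that $k^\kappa\xi_k$ decreases for $k\ge k_0$. A point $x\in G\cap\ZZ^n$ is \emph{good} if, for all $H$,
\begin{equation}\label{good}
\osc(A,x+C_2B_H)\le H .
\end{equation}
This is automatic for $H\ge2w_J$. We say that $x$ \emph{fails at} $H$ if \eqref{good} holds for $H$ and for all the larger values, while $\osc(A,x+B_H)>H/C_2$. Since $C_2B_{H/C_2}\subset B_H$, a point which is not good fails at some $H\le2C_2w_J$.

We show below that, with probability $1-o(1/J)$, at most $k(H)^{-3}|G|$ points fail at a given $H$. For $k_0$ and $J$ large, the expected proportion of good points is then at least $3/4$. It is at least $1/2$ in some deterministic cube of side $r_p$ included in $G$. Let $S$ consist of the highest point of $A$ in each good column of this cube, with $S=\varnothing$ if \eqref{conf} does not hold.

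Property (a) and the first bound of (b) are clear. If $H\ge w_k$, then $B_H$ contains the ball of radius $Hk^{-\kappa}2^k$, by \eqref{R2}. So \eqref{good} gives the second bound of (b). A translation brings the cube to $[0,r_p[^n$.

\subsection{Number of the points which fail at a given height}

Fix $H\le2C_2w_J$ and work at rank $k=k(H)$. Let $\delta$ be given by Proposition \ref{flat}(iv) for $\eta=1/C_2$, and let $\gamma=\delta k^{-4}$. By \eqref{R1}, we can fix $\kappa$ so that $2C_2B_H\subset\gamma B(\xi_k,H)$. We use the paths of Lemma \ref{paths} for $\xi=\xi_k$ and $\rho=\gamma H$.

Tile $\RR^n$ by translates of a parallelepiped which contains $B(\xi_k,H)$ and is comparable to it. We keep the $M$ tiles which meet $G$, and write $T^+$ for the triple of a tile $T$. As $\xi_k\ge2^{\sqrt J}\xi_J$, \eqref{R1} shows that $T^+\subset2G$ and $M\ge2^{c\sqrt J}$.

Let $H^+$ be a power of $C_2$ of order $Ck^\kappa H$. Call $T$ \emph{tame} if $\osc(A,T^+)\le H^+$. We have $B_{H^+}\supset B(k^\kappa\xi_k,H^+)\supset T^+-T$, so every point which fails at $H$ lies in a tame tile. We fix $\kappa_2$ so that $H^\sharp\ge J(w_J+H^+)$ for all the values of $H$ under consideration.

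\medskip\noindent\emph{Levels of the tiles.}
Choose a lattice point $x_T$ in each tile. Let $b_T$ be the number of positive integers in $A_{x_T}$ minus the number of non-positive integers outside $A_{x_T}$. For adjacent tiles, $|b_T-b_{T'}|$ is at most $C$ times the number of edges of $\partial A$ over $T^+$. By the area bound, these differences add up to at most $C|G|\le L^CM$. Hence the family $(b_T)$ belongs to a deterministic set of cardinality at most $L^{CM}$.

If $T$ is tame, then $A$ is admissible over $T^+$ for the height function $h-b_T$, the half-height $2H^+$, and $\RR^n$ in place of $\Omega$. We attach to $(T,b_T)$ the following events of Proposition \ref{flat}:
\begin{itemize}
\item the event of (i) for these data, with corridors of volume at most $\gamma H|T|$, and with a logarithmic multiple $\xi$ of $\xi_k$ such that $B(\xi,2H^+)\subset B(\xi_k,H)$; it involves at most $\exp(\ell^CK^{3n})$ corridors;
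\item the events of (iv) for the boxes $x+B_H$, $x\in T\cap\ZZ^n$, and the slabs of half-height $H$ centred at the integer levels within $2H^+$ of $b_T$.
\end{itemize}
We call $T$ \emph{faulty} if one of these events does not occur. We may take each event to be the assertion made in the proposition, which depends only on the edges with an endpoint over $T^+$. For a fixed family $(b_T)$, the faults thus have a bounded range of dependence, and each has probability at most $\exp(-L^c)$. The probability that more than $k^{-4}M$ tiles are faulty is therefore at most
$$L^{CM}\,2^M\exp(-cL^ck^{-4}M)\le e^{-M}.$$

\noindent\emph{The other tiles.}
Over each tame tile which is not faulty, $A$ fits a corridor $(I_T,O_T)$ over $T^+$. Let $I$ be the union of the $I_T$ and of $\{h\le-H^\sharp\}$, and $O$ the union of the $O_T$ and of $\{h>H^\sharp\}$, over $C_1G$. This is a corridor which $A$ fits. It belongs to a deterministic family of cardinality at most $\exp(\ell^CK^{3n}M)$.

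We apply Lemma \ref{bowl} to this family, with the box $G$, the half-height $H^\sharp$, the width $w_J$ for $\xi^\flat$, and with $\Omega=\RR^n$, $s=-H^\sharp$, $j=1$, $u=|G|$. By \eqref{noise}, $\xi_k^2|G|\gtrsim L^\eps M$. So, with probability at least $1-e^{-M}$,
$$\N(I\setminus Z_2,O\cup Z_1)\lesssim\gamma H|G| .$$
By Lemma \ref{paths}(a), a translate of a path meets boundedly many of the cylinders over the $T^+$. If it meets $I_T$ and $O_T$, it stays at heights $O(w_J+H^+)$, hence above $Z_2$. Thus $\sum_T\N(I_T,O_T)\lesssim\gamma H|G|$.

Apply Lemma \ref{transl} to $U=A$ and to the base $T+C_2B_H$, for each of these tiles, and use the area bound. The defects of $A$ over $x+C_2B_H$, summed over all the points $x$ of these tiles, are at most $C\gamma|G|$. By (iv), each of these points which fails at $H$ has a defect larger than $\delta$. Adding the faulty tiles, at most $Ck^{-4}|G|$ points fail at $H$. This ends the proof of Proposition \ref{one}.

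\section{Second moment and calibration of the constants}

Suppose that $\mu(\Xi)>0$ and that, for some $\alpha\ge0$,
\begin{equation}\label{frost}
\mu(Q_k(p))\le C2^{-\alpha k}\qquad(p\in\Xi,\ k\ge1).
\end{equation}
In each dyadic cube $Q$ of side $2^{-J}$ which meets $\Xi$, choose a slope $p\in\Xi$ and give it the weight $m_p=\mu(Q)$. Translate the construction of Proposition \ref{one} by all the vectors of $r_p\ZZ^n\times\ZZ$, and let $X_p(v)$ be the number of the resulting sets $S$ which contain $v$.

We write $\langle\cdot\rangle$ for the expectation at $v=(x,0)$, averaged over $x$ in a dyadic cube whose side exceeds all the $r_p$. By vertical stationarity, $\langle X_p\rangle\ge1/2$. Let $X=\sum_pm_pX_p$. By property (a) and the Cauchy--Schwarz inequality,
\begin{equation}\label{cs}
\pi(2^{J'})\ge\frac{\mu(\Xi)^2}{4\langle X^2\rangle}.
\end{equation}

Consider two slopes $p,p'$, and write $w_k,w_k'$ for their sequences and $\theta=|p-p'|_\infty$. By (b), $X_p\lesssim w_J$, so that $\langle X_pX_{p'}\rangle\lesssim w_J$ in all cases. We claim that, for $k_0\le k\le J'$ and a large constant $C_3$,
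\begin{equation}\label{pair}
\theta\ge C_3k^\kappa2^{-k}\quad\Longrightarrow\quad\langle X_pX_{p'}\rangle\lesssim w_k+w_k' .
\end{equation}
We may assume that $r=r_{p'}\le r_p$. In a dyadic cube of side $r$, fix a row of $r$ points in a direction $i$ for which $|p_i-p_i'|=\theta$. Fix one set $S$ of slope $p$ over this row. By vertical stationarity, the expected sum of $X_pX_{p'}$ along the row equals $\EE\sum_{S'}|S\cap S'|$. Here $S'$ runs over the sets of slope $p'$, and the points are counted over the row.

By (b), two points of $S\cap S'$ at horizontal distance $j$ satisfy $\theta j\le C(w_k+w'_k)+\theta j/2$. Hence $|S\cap S'|\lesssim\min(r,(w_k+w_k')/\theta)$. On $S$, the quantity $z-p'\cdot x$ varies by at most $C(w_k+\theta r)$ over the row. So at most $C(w_k+\theta r+w_J')$ sets $S'$ meet $S$ there. Since $\theta r\ge w_J'$, the product of these two bounds is $\lesssim r(w_k+w_k')$. This proves \eqref{pair}.

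For each pair we use \eqref{pair} with the least possible $k$, and we put $k=J$ if there is none. In all cases $\theta\le C2^{(\eps-1)k}$. For a dyadic cube $Q$ of side $2^{-k}$, let $Q^*$ be its neighbourhood of radius $C2^{(\eps-1)k}$. Then $\sum_Q\mu(Q^*)\lesssim2^{n\eps k}$. Summing over the cubes $Q$ which meet $\Xi$, we get from the definition of $w_k$ and from \eqref{frost}
\begin{equation}\label{final}
\langle X^2\rangle\lesssim\sum_{k=k_0}^J k^22^{\eps k}\sum_Q\mu(Q)^{1/(4n)}\mu(Q^*)\lesssim\sum_{k=k_0}^J2^{((n+2)\eps-\alpha/(4n))k},
\end{equation}
with constants which do not depend on $J$.

It remains to choose $\alpha$ and $\eps$. Condition \eqref{frost} always holds with $\alpha=0$, and Proposition \ref{geo} provides a set $\Xi$ of positive measure. Then \eqref{cs} and \eqref{final} give $\pi(2^{J'})\ge c\,2^{-(n+2)\eps J}$. As $\pi$ is non-increasing, $J'/J$ tends to $1$, and $\eps$ is arbitrary, Theorem \ref{main1} follows.

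Assume now the hypothesis of Theorem \ref{main2}. The vector $(-p(x),1)$ is normal to $W$ at the highest point of $W$ over $-x$. The crystal is invariant under the symmetries of the lattice, so we can choose $\X$ such that $\mu$ is not carried by a set of dimension zero. For each $\alpha>0$, at most $C2^{\alpha k}$ dyadic cubes of side $2^{-k}$ have mass larger than $2^{-\alpha k}$. The slopes which lie in infinitely many of these cubes form a set of Hausdorff dimension at most $\alpha$. For some $\alpha>0$, this set does not carry $\mu$. We can therefore find $\Xi$ of positive measure which satisfies \eqref{frost} with this $\alpha$. We take $\eps<\alpha/(4n(n+2))$. The sum in \eqref{final} is then bounded, so $\inf_R\pi(R)>0$. This ends the proof of Theorem \ref{main2}.

\end{document}
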